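\documentclass[12pt]{amsart}
\usepackage{amssymb}
\def\R{\mathbb{R}}
\def\cH{\mathcal{H}}
\def\cI{\mathcal{I}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cP{\mathcal{P}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\theoremstyle{plain}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Prescribed degenerate singularities]{Prescribed degenerate singularities in the high activation energy limit in three and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask which degenerate singularities occur in limits of the equation
$$\Delta u_\epsilon=\beta_\epsilon(u_\epsilon)$$
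in dimension $n\ge3$. We prove that every almost everywhere positive domain variation solution of the Bernoulli problem is itself such a limit near each point of an open dense subset of its degenerate set. This subset contains all singular points of moduli of harmonic functions and all triple junctions. No symmetry is assumed, and the result holds for every Lipschitz reaction term. The same solutions are limits of classical solutions with analytic free boundaries. The proof replaces the free boundary by many small holes, whose number, sizes and positions solve a max-min problem of Coulomb type.
\end{abstract}
\maketitle

\section{Introduction}
Our subject is the limit as $\epsilon\to0$ of
\begin{equation}\label{E}
\Delta u_\epsilon=\beta_\epsilon(u_\epsilon)\quad\text{in }\Omega\subset\R^n,\qquad \beta_\epsilon(s)=\tfrac1\epsilon\beta\big(\tfrac s\epsilon\big).
\end{equation}
The function $\beta$ is Lipschitz, positive on $(0,1)$ and zero elsewhere, and its integral is $1/2$. In the theory of premixed flames this is the limit of high activation energy (\cite{BCN}, \cite{BL}). Non-negative solutions are expected to approach solutions of the Bernoulli problem
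\begin{equation}\label{B}
\Delta u=0\ \text{ in }\{u>0\},\qquad |\nabla u|=1\ \text{ on }\partial\{u>0\}.
\end{equation}

Bounded families of solutions are compact by Caffarelli's Lipschitz estimate \cite{Ca}. Their limits solve \eqref{B} in the viscosity sense (Lederman and Wolanski \cite{LW}) and in the sense of domain variations (Weiss \cite{We}). Kriventsov and Weiss \cite{KW} showed that the free boundary of a limit is rectifiable and has locally finite area, and that the slope of the limit there is at most $1$ almost everywhere.

Much less is known about which weak solutions actually are limits. The question is most delicate at {\em degenerate} points, that is, points $x^0\in\partial\{u>0\}$ at which $u(x)=o(|x-x^0|)$. Minimizers have no such points \cite{AC}, while domain variation solutions can have many. By a {\em positive domain variation solution} we mean a locally Lipschitz function $u\ge0$ which is positive almost everywhere, is harmonic in $\{u>0\}$, and satisfies
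\begin{equation}\label{dv}
\int|\nabla u|^2\dv\phi-2\nabla u\cdot D\phi\,\nabla u=0\qquad\text{for all }\phi\in C_c^1(\Omega;\R^n).
\end{equation}
The modulus of any nonzero harmonic function is an example, and so is the cross $|x_1^2-x_2^2|$ in particular. Another example is the triple junction $|\mathrm{Re}\,(x_1+ix_2)^{3/2}|$.

J.-M. Roquejoffre asked whether such singularities arise from \eqref{E} (see \cite{WZ}). Weiss and Zhang \cite{WZ} used dihedral symmetry to construct a planar limit with a degenerate point, without identifying that limit. The wedges $\theta|x_n|$, $0<\theta<1$, are limits of periodic classical solutions (\cite{BSS}, \cite{Tr}, \cite{KW}), and further periodic solutions are constructed in \cite{BK}. We know of no earlier construction of a prescribed degenerate singularity that depends on more than two variables.

We call a function $u$ {\em attainable} in a bounded convex open set $\Omega$ if the following holds for every $\Omega'\Subset\Omega$:
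\begin{enumerate}
\item[(a)] $u$ is a uniform limit in $\Omega'$ of non-negative classical solutions of \eqref{B} with analytic free boundaries;
\item[(b)] for every $\beta$ as above there are solutions $u_\epsilon\ge0$ of \eqref{E} in $\Omega'$, defined for all small $\epsilon$, which converge uniformly to $u$.
\end{enumerate}
Let $u$ be a positive domain variation solution and $\mathcal D$ its set of degenerate points. The {\em branch set} $\mathcal B\subset\mathcal D$ consists of the points near which $u$ is not the modulus of a harmonic function. The {\em order} of $u$ at $x$ is Almgren's frequency $\lim_{r\to0}r\int_{B_r(x)}|\nabla u|^2/\int_{\partial B_r(x)}u^2$. Let $\mathcal J$ be the set of points of $\mathcal B$ near which the order is not constant on $\mathcal B$.

\begin{thma}
Let $n\ge3$ and let $u$ be a positive domain variation solution. Then $u$ is attainable in a ball around every point of $\mathcal D\setminus\mathcal J$. The set $\mathcal D\setminus\mathcal J$ is open and dense in $\mathcal D$. It contains $\mathcal D\setminus\mathcal B$ and every point of order $3/2$.
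\end{thma}

It is $u$ itself that is obtained as a limit, and not only its tangent function. Known regularity results (\cite{TT}, \cite{Kr}, \cite{Do}) reduce Theorem A to the next theorem, whose proof does not use them.

Near a smooth submanifold $\Sigma$ of codimension two we use normal coordinates $y\in\Sigma$, $z=re^{i\theta}$. Let $k\ge3$ be odd. We say that $u$ has a {\em $k$-fold junction} at $x^0\in\Sigma$ if near $x^0$
\begin{equation}\label{junction}
u=|h|,\qquad h=r^{k/2}A_0(r,\theta,y),\qquad \Delta h=0\ \text{ for }r>0,
\end{equation}
where $A_0$ is smooth up to $r=0$, changes sign under $\theta\mapsto\theta+2\pi$, and $A_0(0,\cdot,x^0)\not\equiv0$.

\begin{thmb}
Let $n\ge3$.

1) There is $\eta_0=\eta_0(n)>0$ such that $|h|$ is attainable in a bounded convex open set $\Omega$ whenever $h$ is harmonic in $\Omega$ and $|\nabla h|\le\eta_0$ on $\{h=0\}$.

2) A function with a $k$-fold junction at $x^0$ is attainable in a ball around $x^0$.
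\end{thmb}

Thus in dimension $n\ge 3$ Roquejoffre's question has a positive answer for both kinds of singularity, with arbitrary geometry. For instance, $|P|$ is attainable near the origin for every homogeneous harmonic polynomial $P$ of degree at least two. Some bound on the slope in 1) is necessary by \cite{KW}, and it holds automatically near a degenerate point. We do not treat the points of $\mathcal J$, slopes between $\eta_0$ and $1$, or the case $n=2$.

Section \ref{S3} shows that classical solutions, stable or not, are limits of \eqref{E} if their zero set consists of finitely many convex holes. Sections \ref{S4}--\ref{S7} replace a sheet of the free boundary by about $\rho^{1-n}$ holes of radius $\rho$. The reduced energy is maximized over the number, the sizes and the tangential positions of the holes, and minimized over their normal positions. The minimization is not convex in general. We make it convex by a feedback term built from harmonic polynomials, which does not alter the equation. In Section \ref{S8} a junction is resolved by two such replacements at very different scales.

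Several ideas come from elsewhere. Many concentration points were placed by maximizing a reduced energy in \cite{LNW}, and Chu and Stern \cite{CS} place the necks of minimal surface doublings at critical points of a Coulomb-type energy. Lemma \ref{pot} adapts Lieb's argument for the separation of Coulomb minimizers (see \cite{RS}). Lemma \ref{interior} uses Stampacchia's truncation method. Barriers made of one-dimensional profiles are classical in this subject (\cite{BCN}, \cite{CV}).

\section{Notation}\label{S2}
Throughout, $n\ge3$, $\omega=\cH^{n-1}(\partial B_1)$, $c_0=1/(n-2)$ and $\Phi(x)=c_0\omega^{-1}|x|^{2-n}$, so that $-\Delta\Phi=\delta_0$. We also write $\Phi(R)$ for the value of $\Phi$ on $\partial B_R$.

A {\em hole} is a compact convex body whose boundary is smooth and positively curved. For a finite disjoint union $K$ of holes put $\sigma_K=\cH^{n-1}\llcorner\partial K$. A function $v\in C(D)$ is a {\em perforated solution} in $D$, with holes $K$, if
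$$v=0\ \text{ in }D\cap K,\qquad\Delta v=\sigma_K\ \text{ in }D.$$
Then $v$ is harmonic outside $K$, its exterior normal derivative on $\partial K$ is $1$, and $D\cap\partial K$ is analytic \cite{KN}. (For this it suffices that $\partial K$ be of class $C^{2,1/2}$.) A perforated solution may change sign. If $v>0$ in $D\setminus K$, it solves \eqref{B} and we call it {\em classical}.

Holes that cross the boundary of the domain are removed by {\em trimming}. Let $\Omega'\Subset\Omega''$ be bounded and convex, and suppose that all holes have diameter less than $\dist(\Omega',\partial\Omega'')$. Delete from $\Omega''$ the holes that are not contained in it. The resulting open set contains $\overline{\Omega'}$ and all remaining holes, and its complement is connected.

We use Runge's theorem in the following form \cite{Ga}: a function harmonic near a compact set with connected complement is a uniform limit of harmonic polynomials on that set.

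\section{Construction of $\epsilon$-solutions}\label{S3}
\begin{prop}\label{eps}
Let $u$ be a classical solution in a bounded open set $D$, with holes $K\subset D$, and let $D'\Subset D$. Then for all small $\epsilon$ there are solutions $u_\epsilon\ge0$ of \eqref{E} in $D'$ which converge uniformly to $u$.
\end{prop}

\begin{proof}
If $K=\emptyset$, take $u+\epsilon$. Otherwise it suffices to find, for each small $\tau>0$ and all $\epsilon<\epsilon(\tau)$, a solution with $|u_\epsilon-u|\le C\tau$. Here $C$ does not depend on $\tau$ or $\epsilon$.

{\em Step 1: barriers.} Let $\tilde u$ be the harmonic continuation of $u$ from the outside across $\partial K$. For a small fixed $s>0$ let $T=\{|\tilde u|<s\}$ be the corresponding collar of $\partial K$, let $T'=\{s/2\le\tilde u\le s\}\subset\overline T$, and let $O=K\cup T$. The components of $O$ are smooth and convex. With $\nu$ the outer normal of $K$, put
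$$\mathcal Rz=\partial_\nu z-\tilde u_{\nu\nu}z\ \text{ on }\partial K,\qquad z_0=1-\frac{\tilde u}{4s}-\frac{\tilde u^2}{4s^2}.$$
For small $s$ we have $\frac12\le z_0\le\frac32$, $\Delta z_0\le-1$ and $\mathcal Rz_0\le-1$. So $z_0$ is a positive strict supersolution of the problem
$$\Delta z=0\ \text{ in }O\setminus K,\qquad\mathcal Rz=0\ \text{ on }\partial K,\qquad z=g\ \text{ on }\partial O.$$
This problem therefore has a unique solution $Zg$ for each $g\in C(\partial O)$. We extend $Zg$ to $T$, linearly in $g$, with $C^3$-norm at most $C\|g\|$ on $\{\tilde u\le s/2\}$.

Let $\|g\|\le\tau$ and $d_\pm=\tilde u+Zg\pm\tau^{3/2}z_0$. On $\{|d_\pm|\le\tau^2\}$, Taylor's formula at the nearest point of $\partial K$ gives $|\nabla d_\pm|=1\pm\tau^{3/2}\mathcal Rz_0+O(\tau^2)$. On $\{d_\pm\ge0\}$ we have $|\Delta Zg|\le C\tau^2$. Hence
\begin{equation}\label{dpm}
\pm(|\nabla d_\pm|-1)\le0\ \text{ on }\{|d_\pm|\le\tau^2\},\qquad\pm\Delta d_\pm\le0\ \text{ on }\{d_\pm\ge0\}.
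\end{equation}
Let $\varphi_\pm$ be constant on $(-\infty,0]$ and solve $\varphi''=\beta(\varphi)$ on $(0,\infty)$, with
$$\varphi_-(0)=0,\quad\varphi_-'(0+)=\tau,\qquad 2\int_0^{\varphi_+(0)}\beta=\tau^2,\quad\varphi_+'(0)=0.$$
Both functions are nondecreasing. After a finite time they exceed $1$ and are affine with slope $\sqrt{1\mp\tau^2}$. Put $v_\pm=\epsilon\varphi_\pm(d_\pm/\epsilon)$, extended by constants to $O$. In $\{d_\pm>0\}$,
$$\Delta v_\pm=\beta_\epsilon(v_\pm)|\nabla d_\pm|^2+\varphi_\pm'\Delta d_\pm.$$
By \eqref{dpm}, for small $\epsilon$ the function $v_-$ is a weak subsolution of \eqref{E} and $v_+$ is a weak supersolution. Moreover $v_\pm-\sqrt{1\mp\tau^2}\max(d_\pm,0)\to0$ as $\epsilon\to0$, uniformly in $x$ and $g$. It follows that $0\le v_-\le v_+$ in $O$, that $v_-\le u+g\le v_+$ on $\partial O$, and that
\begin{equation}\label{trap}
|v_\pm-u|\le C\tau\ \text{ in }O,\qquad|v_\pm-u-Zg|\le C_1\tau^{3/2}\ \text{ in }T'.
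\end{equation}

{\em Step 2: continuation beyond $O$.} Fix $\chi\in C_c^\infty(O)$ equal to $1$ near the closure of $O\setminus T'$. For $e\in C(T')$ let $Pe=\Phi*(2\nabla\chi\cdot\nabla e+e\Delta\chi)$. As a map into $C(\partial O)$, $P$ is compact. Suppose that $e$ is harmonic inside $T'$. Then $\chi e+Pe$ is harmonic outside the closure of $O\setminus T'$, and $(1-\chi)e-Pe$ is harmonic in $O$. Consequently, if
\begin{equation}\label{match}
e-Pe=p\quad\text{on }\partial O
\end{equation}
for a harmonic polynomial $p$, then $p+Pe$ continues $e$ harmonically to $\R^n\setminus O$.

The operator $I-PZ$ on $C(\partial O)$ has closed range of finite codimension. Harmonic polynomials are dense in $C(\partial O)$: solve the Dirichlet problem, dilate in each component, and apply Runge's theorem. So there are bounded linear maps $R_1$ and $R_2$ on $C(\partial O)$ with $(I-PZ)R_1-R_2=I$, where $R_2$ takes values in a finite-dimensional space of harmonic polynomials.

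{\em Step 3: a fixed point.} Let $\mathcal G$ be the closure of $\{R_1Pe:\|e\|_{C(T')}\le C_1\tau^{3/2}\}$. It is compact and convex, and lies in the ball of radius $\tau$. Given $(g,v)\in\mathcal G\times C(\overline O)$, put $\bar v=\min(\max(v,v_-),v_+)$, using the barriers belonging to $g$. With $\lambda=\mathrm{Lip}\,\beta_\epsilon$ define $(g',v')$ by $g'=R_1P(\bar v-u-Zg)$ and
$$-\Delta v'+\lambda v'=\lambda\bar v-\beta_\epsilon(\bar v)\ \text{ in }O,\qquad v'=u+g\ \text{ on }\partial O.$$
Then $g'\in\mathcal G$ by \eqref{trap}, and $v_-\le v'\le v_+$ by comparison. The map is continuous with relatively compact image, so it has a fixed point $(g,v)$. There $\bar v=v$, so $v$ solves \eqref{E} in $O$. The function $e=v-u$ is harmonic inside $T'$ and satisfies \eqref{match} with $p=R_2P(e-Zg)$.

Let $u_\epsilon=v$ in $O$ and $u_\epsilon=u+p+Pe$ in $D\setminus O$. Then $|u_\epsilon-u|\le C\tau$. For small $\tau$ and $\epsilon$ we have $u_\epsilon>\epsilon$ in $D'\setminus O$, so $u_\epsilon$ solves \eqref{E} in $D'$.
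\end{proof}

\section{Perturbation of holes}\label{S4}
Let $K$ be a finite disjoint union of holes. For a function $f$ on $\partial K$, let $\sigma[f]$ be the density on $\partial K$ whose potential equals $f$ there. If $f$ is harmonic near $K$, then $f-\Phi*\sigma[f]$ is a perforated solution near $K$ exactly when $\sigma[f]=1$. Define
$$\cE(K,f)=\frac12\int_{\partial K}f\,\sigma[f]-\frac12|K|.$$
We write nearby sets as normal graphs $K_\phi$ with $\phi\in C^{2,1/2}(\partial K)$. By Schauder theory, $\cE$ and $\sigma\in C^{1,1/2}$ depend smoothly on $(\phi,f)$. For a variation with normal velocity $\dot\phi$, Hadamard's formula reads
\begin{equation}\label{had}
\dot\cE=\int_{\partial K}\sigma\dot f+\tfrac12(\sigma^2-1)\dot\phi.
\end{equation}
At a pair with $\sigma=1$ we have $\dot\sigma=\mathcal A\dot\phi+\sigma[\dot f]$. Here $\mathcal A$ is the exterior Dirichlet-to-Neumann operator minus the sum of the principal curvatures. It is symmetric, and it is Fredholm of index zero from $C^{2,1/2}$ to $C^{1,1/2}$. On the unit sphere, $\mathcal A$ and $\sigma[\cdot]$ multiply spherical harmonics of degree $l$ by $l-1$ and $2l+n-2$ respectively.

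Let $X\subset L^2(B_2)$ be the space of harmonic functions orthogonal to the affine functions, and let $\Pi$ be the orthogonal projection onto $X$. When an element of $X$ is used as a charge, it is extended by zero.

\begin{lem}\label{one}
There are a compact interval $I\subset[\omega/2,2\omega]$ centered at $\omega$ and $r_0>0$ with the following property. For $q\in I$ and $f\in X$ with $\|f\|\le r_0$ there are $\alpha\in\R$, $b\in\R^n$ and a hole $K=K(q,f)\subset B_{3/2}$ such that
\begin{equation}\label{single}
\Phi*\sigma_K=\alpha+b\cdot x+f\ \text{ on }K,\qquad\int(b+\nabla f)\,d\sigma_K=0.
\end{equation}
There is also a smooth function $G(q,f)$, with bounded derivatives up to order two, such that $M=\nabla_fG\in X$ satisfies:

1) $\partial_qG=c_0-\alpha$, and $\sigma_K$ and $q\delta_0+M(q,f)$ agree on harmonic functions in $L^2(B_2)$;

2) $M(q,\cdot)$ commutes with $O(n)$, and $M(q,0)=0$;

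3) $G(\omega,0)=0$ and $\partial_qG(q,0)=c_0\big(1-(q/\omega)^{1/(n-1)}\big)$, so that $G(q,0)\le0$.
\end{lem}

\begin{proof}
Consider, for $(\phi,\alpha,b)$, the equations
$$\sigma[\alpha+b\cdot x+f]=1,\qquad\int d\sigma_{K_\phi}=q,\qquad\int x\,d\sigma_{K_\phi}=0.$$
For $f=0$ they are solved by the ball of radius $R=(q/\omega)^{1/(n-1)}$, with $\alpha=c_0R$ and $b=0$. Their linearization at the unit ball is Fredholm of index zero. For an element of its kernel, the last two equations show that $\dot\phi$ has no components of degree $0$ or $1$. The first equation then gives $\dot\alpha=0$, $\dot b=0$ and $\dot\phi=0$. So the implicit function theorem applies, and the solution is equivariant by uniqueness.

The second identity in \eqref{single} follows from \eqref{had} by translating $K$ and $\alpha+b\cdot x+f$ together. Put $G=\cE(K,\alpha+b\cdot x+f)+(c_0-\alpha)q+\text{const}$, normalized by $G(\omega,0)=0$. By \eqref{had}, $\dot G=\int\dot f\,d\sigma_K+(c_0-\alpha)\dot q$. This gives 1)--3).
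\end{proof}

Next let $w$ be a perforated solution near $K$. Let $V\supset K$ be a union of small convex open neighborhoods of the holes, with disjoint closures, and let $X_V$ be the space of harmonic functions in $L^2(V)$. The holes persist under perturbation even if $\mathcal A$ has a kernel, provided that we may add a harmonic polynomial.

\begin{lem}\label{persist}
There is a finite-dimensional space $\cP$ of harmonic polynomials with the following property. For small $(\ell,g)\in\cP^*\times X_V$ there are $p\in\cP$ and $K'=K_\phi$, with $(p,\phi)$ smooth in $(\ell,g)$ and zero at the origin, such that
$$w+g+p-\Phi*(\sigma_{K'}-\sigma_K)=0\quad\text{on }K'.$$
There is a smooth function $\Psi_0(\ell,g)$ with $D_\ell\Psi_0=p$ and $D_g\Psi_0=\sigma_{K'}-\sigma_K$.
\end{lem}

\begin{proof}
Suppose that $\int\dot\phi\,\sigma[p]=\int p\,\sigma[\dot\phi]$ vanishes for all harmonic polynomials $p$. Then $\Phi*\sigma[\dot\phi]$ vanishes near infinity, hence outside $K$, and so $\dot\phi=0$. We may therefore choose $\cP$ such that $\int\dot\phi\,\sigma[p]$ is a nondegenerate pairing of $\ker\mathcal A$ with $\cP$.

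The function $f_0=w+\Phi*\sigma_K$ is harmonic in $V$. Consider
$$(\phi,p)\mapsto\cE(K_\phi,f_0+g+p)-\int(g+p)\,d\sigma_K+\ell(p)-\frac12\int_{\partial K}p\,\sigma[p].$$
For $(\ell,g)=0$ the origin is a critical point. The linearized equations there are $\mathcal A\dot\phi+\sigma[\dot p]=0$ and $\int\dot\phi\,\sigma[p']=0$ for all $p'\in\cP$. Testing the first with $\ker\mathcal A$ gives $\dot p=0$, and then the second gives $\dot\phi=0$. The system has index zero, so the implicit function theorem continues the critical point. Let $\Psi_0$ be the critical value. All assertions follow from \eqref{had}.
\end{proof}

\section{A max-min problem}\label{S5}
This section and the next two prove the following proposition. We write $\partial_\nu^\pm w$ for the limits of $\nu\cdot\nabla w$ from the two sides of a hypersurface.

\begin{prop}\label{sheet}
There is $\eta=\eta(n)>0$ with the following property. Let $D$ be bounded and open, and let $K\subset D$ be a finite, possibly empty, disjoint union of holes. Let $S\subset D\setminus K$ be a smooth embedded hypersurface with unit normal $\nu$, no compact subset of which disconnects $\R^n$. Let $\Gamma\subset S$ be closed in $D$. Suppose that $w$ is locally Lipschitz in $D$, is $C^1$ up to $S$ from either side, and satisfies:
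\begin{enumerate}
\item[(H1)] $\Delta w=a\,\cH^{n-1}\llcorner\Gamma+\sigma_K$ with $a\ge0$, $w=0$ on $\Gamma\cup K$, and $|\nabla w|\le\eta$ on both sides of $\Gamma$.
\item[(H2)] For each compact $E\subset S$ there is $c>0$ such that
$$w\le-c\dist(\cdot,\Gamma)^2\quad\text{and}\quad c\,|\partial_\nu^+w+\partial_\nu^-w|\le|w|\qquad\text{on }E,$$
and $\int_{\Gamma\cap B_r(x)}a\ge c\,r^{n-1/2}$ for $x\in E\cap\Gamma$ and $r\le c$.
\end{enumerate}
Let $D'\Subset D$. Then for small $\rho>0$ there are perforated solutions $v$ in $D'$ which converge uniformly to $w$ as $\rho\to0$. Their holes are perturbations of those of $K$, converging to them, together with new holes of diameter at most $3\rho$. Moreover:
\begin{enumerate}
\item[(i)] If $w>0$ in $D\setminus(\Gamma\cup K)$, then $v$ is classical.
\item[(ii)] If $K=\emptyset$ and $|\nabla w|\le\eta/(2n)$ in $D$, then $|\nabla v|\le\eta/2$ at all zeros of $v$ outside the holes.
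\end{enumerate}
\end{prop}

The exponent $n-1/2$ allows $\Gamma$ to have an edge at which $a$ vanishes like a square root.

We may assume that $\Gamma\ne\emptyset$ and $K\subset D'$. Fix $\zeta\in C_c^\infty(D;[0,1])$ and open sets $D'\Subset D_1\Subset D_2$ such that $\zeta=1$ near $\overline{D_2}$. Put
$$W=\zeta w,\qquad\mu=\zeta a\,\cH^{n-1}\llcorner\Gamma,\qquad H=W+\Phi*\mu.$$
Since $\Delta H=2\nabla\zeta\cdot\nabla w+w\Delta\zeta+\sigma_K$, the function $H$ is $C^1$ outside $K$, and it is harmonic there in the interior of $\{\zeta=1\}$.

Fix a compact set $S_0\subset S$ whose relative interior contains $\Gamma\cap\supp\zeta$. Fix a smooth bounded neighborhood $U$ of $S_0$, and $V\Subset D'\setminus\Gamma$ as in Lemma \ref{persist}, with $\overline U\cap\overline V=\emptyset$. Let $Y$ be a Sobolev space $W^{s,2}(U)$ that embeds into $C^4(\overline U)$. For $y\in S_0$ let $\delta_y'$ be the functional $\varphi\mapsto\partial_\nu\varphi(y)$. Let $Y_S^*\subset Y^*$ be the closed span of all $\delta_y$ and $\delta'_y$ with $y\in S_0$.

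There are four parameters, chosen in this order: $L$ large, depending only on $n$; then $\tau$ small; then $\Lambda$ large; finally $\rho$ small. We set $\eta=L^{-2n}$. Constants $C,c$ depend only on $n$. Constants $C_*,c_*$ may also depend on $L$ and on the data just fixed, but not on $\tau$, $\Lambda$ or $\rho$. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $\rho\to0$ and may depend on $\tau$ and $\Lambda$.

\subsection*{The feedback}
Let $\kappa(x,y)=(4\omega)^{-1}(|x-y|^2+r^2)^{-n/2}$. By (H2) we can fix $r>0$ so small that
\begin{equation}\label{kappa}
\int\kappa(x,y)\,d\mu(y)\ge4\Lambda/\omega\qquad\text{for all }x\in\Gamma\cap\overline{D_2}.
\end{equation}
Let $d$ be a smooth function which equals the signed distance to $S$ near $S_0$. The kernel $d(x)d(y)\kappa(x,y)$ defines a compact symmetric bilinear form $k$ on $Y^*$, and
\begin{equation}\label{k}
k[\delta_x,\cdot]=0,\qquad k[\delta_x',\delta_y']=\kappa(x,y)\qquad\text{for }x,y\in S_0.
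\end{equation}

\begin{lem}\label{feedback}
There is a smooth function $\Psi(\xi,s)$ on $Y^*\times\R$, with bounded second derivatives, such that $\psi=D_\xi\Psi\in Y$ vanishes at the origin and the following holds.

1) For small $(\xi,s)$ there are a harmonic polynomial $p$ and holes $K'=K_\phi$ such that
$$s+\psi=p-\Phi*(\sigma_{K'}-\sigma_K).$$
If $\psi$ is extended to $\R^n$ by this formula, then $w-\Phi*\xi+s+\psi=0$ on $K'$. The polynomial $p$ lies in a fixed finite-dimensional space, and $p$ and $\phi$ are $O(\|\xi\|+|s|)$.

2) At every point of $Y^*\times\R$, and for all $\xi',\xi''\in Y_S^*$,
$$|(D_\xi^2\Psi-k)[\xi',\xi'']|\le\tau\|\xi'\|\|\xi''\|,\qquad|\langle\xi',\partial_s\psi\rangle|\le\tau\|\xi'\|.$$
\end{lem}

\begin{proof}
We first claim that for $\varphi\in Y$ there are harmonic polynomials $h$ for which $\|h\|_{L^2(V)}$ and the norm of $h-\varphi$ as a functional on $Y_S^*$ are both arbitrarily small. By the Hahn--Banach theorem it suffices to show the following: if $\xi\in Y_S^*$, $g\in X_V$, and $\xi+g\chi_V$ annihilates all harmonic polynomials, then $\xi=0$.

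The potential of $\xi+g\chi_V$ vanishes near infinity, and hence on the connected complement of $S_0\cup\overline V$. Near $S_0$ it is thus a distribution supported in $S$, and its Laplacian $-\xi$ has transversal order at most one. But the Laplacian raises the transversal order of a nonzero distribution supported in $S$ by exactly two. So the potential vanishes near $S_0$, and $\xi=0$.

For harmonic polynomials $h_0,\dots,h_N$ and $\lambda\in\R^N$ put $h=sh_0+\sum\lambda_lh_l$ and
$$\Psi_1(\xi,s,\lambda)=\Psi_0(\xi|_\cP,\,h-\Phi*\xi)+\langle\xi,h-s\rangle+Q(s,\lambda).$$
Here $\Psi_0=0$ if $K=\emptyset$, and $Q$ is a quadratic form. By Lemma \ref{persist}, $D_\xi\Psi_1$ satisfies the two identities in 1) for all small $\lambda$. Given signs $\varepsilon_l=\pm1$, choose $Q$ so that the quadratic part of $\Psi_1$ at the origin is
$$\tfrac12k_0[\xi,\xi]+\langle\xi,h+\mathcal Th-s\rangle-\tfrac12\sum\varepsilon_l\lambda_l^2.$$
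The bounded operator $\mathcal T:X_V\to Y$ and the form $k_0$ do not depend on the $h_l$. The form $k_0$ is compact, because $\xi\mapsto(\xi|_\cP,\Phi*\xi|_V)$ is compact. We eliminate $\lambda$ from the equation $D_\lambda\Psi_1=0$. This gives a function $\Psi(\xi,s)$ near the origin which satisfies 1), and at the origin
$$D_\xi^2\Psi=k_0+\sum\varepsilon_l(h_l+\mathcal Th_l)^{\otimes2},\qquad\partial_s\psi=h_0+\mathcal Th_0-1.$$

Now approximate $k-k_0$ in norm by a finite sum $\sum\varepsilon_l\varphi_l^{\otimes2}$ with $\varphi_l\in Y$. Choose $h_l$ by the claim applied to $\varphi_l$, and $h_0$ by the claim applied to $1$. Then 2) holds at the origin with $\tau/2$ in place of $\tau$. Finally multiply the cubic Taylor remainder of $\Psi$ by a cutoff function supported in a small ball of the Hilbert space $Y^*\times\R$. The resulting function is defined everywhere, and its Hessian is everywhere within $\tau/2$ of its Hessian at the origin.
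\end{proof}

\subsection*{The reduced energy}
We magnify by $1/\rho$. For a function $\varphi$ put $\varphi_\rho(x)=\varphi(\rho x)/\rho$. For a measure $\sigma$ in the magnified variable put $\langle\sigma^\rho,\varphi\rangle=\rho^{n-1}\langle\sigma,\varphi(\rho\,\cdot)\rangle$. Then $(\Phi*\sigma^\rho)_\rho=\Phi*\sigma$.

A {\em configuration} $Z$ is a finite, possibly empty, list of {\em particles} $(y_i,q_i)\in(S_0/\rho)\times I$ with $d_{ij}=|y_i-y_j|\ge L$ for $i\ne j$. It has at most $C_*\rho^{1-n}$ members. Write $\nu_i=\nu(\rho y_i)$ and $\gamma_{ij}=(L+d_{ij})^{-n}$. Since $S$ is smooth, for small $\rho$
\begin{equation}\label{geom}
\begin{gathered}
|\nu_i-\nu_j|\le C_*\rho\,d_{ij},\qquad|(y_i-y_j)\cdot\nu_i|\le C_*\rho\,d_{ij}^2,\\
\sum_j\gamma_{ij}\le CL^{-n},\qquad\sum_{j\ne i}d_{ij}^{2-n}\le C_*/\rho.
\end{gathered}
\end{equation}
From $\gamma_{ij}\gamma_{jl}\le2^n\gamma_{il}(\gamma_{ij}+\gamma_{jl})$ we get $\sum_j\gamma_{ij}\gamma_{jl}\le CL^{-n}\gamma_{il}$. For large $L$ and non-negative numbers $a_j,s_j$ it follows that
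\begin{equation}\label{absorb}
a_j\le s_j+C\sum_l\gamma_{jl}a_l\ \text{ for all }j\quad\Longrightarrow\quad\sum_j\gamma_{ij}a_j\le2\sum_j\gamma_{ij}s_j.
\end{equation}

Take points $x_i$ with $|x_i-y_i|\le1$, and $f_i,m_i\in X$. Let $\hat\sigma_i=q_i\delta_0+m_i$, let $\sigma_i$ be its translate by $x_i$, and put $\xi=(\sum\sigma_i)^\rho-\mu$. Define
\begin{equation}\label{J}
\begin{split}
J={}&\sum_i\big(G(q_i,f_i)-\langle m_i,f_i\rangle\big)\\
&+\sum_i\langle\sigma_i,H_\rho\rangle-\frac12\sum_{i\ne j}\langle\sigma_i,\Phi*\sigma_j\rangle+\rho^{-n}\Psi(\xi,c_0\rho).
\end{split}
\end{equation}
With $\psi=\psi(\xi,c_0\rho)$, the field acting on the $i$-th particle is
$$g_i(z)=\Big(H_\rho+\psi_\rho-\sum_{j\ne i}\Phi*\sigma_j\Big)(x_i+z),\qquad z\in B_3.$$
The function $J$ is critical in $(f,m)$ exactly when
\begin{equation}\label{fm}
m_i=M(q_i,f_i),\qquad f_i=\Pi g_i.
\end{equation}
We regard \eqref{fm} as a fixed point equation on $\{\max\|f_i\|\le r_0\}$. The term $H_\rho$ contributes $o(1)$ to $\Pi g_i$, because $H$ is $C^1$. The term $\psi_\rho$ contributes $O(\rho)$, with Lipschitz constant $O(\rho)$ in $f$. The $j$-th particle contributes at most $Cd_{ij}^{-n}$, with Lipschitz constant at most $Cd_{ij}^{-n}$. So the map is a contraction, and its fixed point satisfies
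\begin{equation}\label{fsmall}
\|f_i\|+\|m_i\|+\|\Pi g_i\|\le CL^{-n}.
\end{equation}
From now on $(f,m)$ is this fixed point. Then $J$ is a $C^1$ function of $(x,q)$, and
\begin{equation}\label{grad}
\nabla_{x_i}J=\langle\hat\sigma_i,\nabla g_i\rangle,\qquad\partial_{q_i}J=\partial_qG(q_i,f_i)+g_i(0).
\end{equation}

Let $\cI=\{i:\rho y_i\in D_1\}$. Call $t=(t_i)$ {\em admissible} if $|t_i|\le\tau$ for $i\in\cI$ and $t_i=0$ for $i\notin\cI$. Let $J(Z,t)$ be the value of $J$ at $x_i=y_i+t_i\nu_i$. It is smooth in $(t_i)_{i\in\cI}$. Put
$$\cF(Z)=\min\{J(Z,t):t\text{ admissible}\}.$$
Since $D_1$ is open, $\cF$ is upper semicontinuous. So it attains its maximum over all configurations, with all numbers of particles. {\em From now on $Z$ is a maximizer.} Put
$$\xi_0=\Big(\sum q_j\delta_{y_j}\Big)^\rho-\mu,\qquad e=-(\Phi*\xi_0)_\rho,\qquad e_i=e+q_i\Phi(\cdot-y_i).$$
Then $H_\rho-\sum q_j\Phi(\cdot-y_j)=W_\rho+e$.

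\begin{lem}\label{addremove}
With $\vartheta=CL^{-2n}+C_*\tau(1+\|\xi_0\|/\rho)$ we have:

1) $|g_i(0)-(W_\rho+e_i)(y_i)|\le\vartheta$ for all $i$ and all admissible $t$;

2) $(W_\rho+e_i)(y_i)\ge-\vartheta$ for all $i$;

3) $(W_\rho+e)(y)\le\vartheta$ if $y\in S_0/\rho$ and $|y-y_j|\ge L$ for all $j$.
\end{lem}

\begin{proof}
For every point $x$ we have $|(x-y_j)\cdot\nu_j|\le\dist(x,S_0/\rho)+C_*\rho|x-y_j|^2$. We use this to bound $\partial_{\nu_j}\Phi$ along the segment from $y_j$ to $x_j$. Since $m_j$ annihilates affine functions, its potential is at most $CL^{-n}|x-y_j|^{-n}$ when $|x-y_j|\ge L/4$. Summing over $j$ gives
\begin{equation}\label{shift}
\sum_{j:\,|x-y_j|\ge L/4}|\Phi*\sigma_j(x)-q_j\Phi(x-y_j)|\le CL^{-2n}+C_*\tau.
\end{equation}
In the same way, $H_\rho-\sum_{j\ne i}q_j\Phi(\cdot-y_j)$ changes by at most $C_*\tau$ between $y_i$ and $x_i$.

By Taylor's formula $\xi=\xi_0+\xi_1+\xi_2$, where
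$$\xi_1=\rho^n\sum q_jt_j\delta'_{\rho y_j},\qquad\|\xi_1\|\le C_*\rho,\qquad\|\xi_2\|\le C_*\rho^2.$$
Both $\xi_0$ and $\xi_1$ lie in $Y_S^*$. So Lemma \ref{feedback} and \eqref{k} give, for small $\rho$,
\begin{equation}\label{psi}
\|\psi\|_Y=O(\rho+\|\xi_0\|),\qquad|\psi|\le C_*\tau(\rho+\|\xi_0\|)\ \text{ on }S_0.
\end{equation}
This proves 1).

Now let $i$ be a particle of $Z$, or a particle added to $Z$; in the latter case put $e_i=e$. Multiply $\sigma_i$ by a factor $\theta\in[0,1]$ in the second line of \eqref{J}, including in $\xi$. In \eqref{fm} the $i$-th equation becomes $f_i=\theta\Pi g_i$. All the estimates above persist, since a single particle contributes at most $C_*\rho^{n-1}\le C_*\rho^2$ to $\xi$. The derivative of the reduced energy in $\theta$ is $\langle\hat\sigma_i,g_i\rangle$, and at $\theta=0$ we have $f_i=m_i=0$. Therefore
$$\big|J_{\text{with }i}-J_{\text{without }i}-G(q_i,0)-q_i(W_\rho+e_i)(y_i)\big|\le q_i\vartheta$$
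for every admissible $t$, after enlarging the constants in $\vartheta$.

For 2), take the minimizing $t$ of the configuration without $i$, put $t_i=0$, and use the maximality of $Z$ and $G(q_i,0)\le0$. For 3), add the particle $(y,\omega)$, take the minimizing $t$ of the enlarged configuration, and use the maximality of $Z$ and $G(\omega,0)=0$.
\end{proof}

\begin{lem}\label{pot}
If $\tau$ is small, the following holds.

1) $d_{ij}>2L$ for $i\ne j$, and $|W_\rho(y_i)|+|g_i(0)|\le CL^{1-n}$.

2) $|e_i|\le CL^{2-n}$ in $B_{L/4}(y_i)$, and $|e|\le CL^{2-n}$ outside all these balls.

3) $\|\xi_0\|\le C_*\rho$, and $|\langle\xi_0,\varphi\rangle|\le C\rho\,r^n\|\Delta\varphi\|_\infty$ for $\varphi\in C_c^2(B_r(x))$ and $r\ge\rho$.
\end{lem}

\begin{proof}
The negative part of $\Delta e$ is carried by $\Gamma/\rho$ and has density at most $2\eta$. For $R\le L^2$, the mean of $e$ over $\partial B_R(y)$ is therefore at least
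\begin{equation}\label{mean}
e(y)+\sum_jq_j\big(\Phi(y-y_j)-\Phi(R)\big)^+-C\eta R.
\end{equation}
The same holds for $e_i$, with the sum taken over $j\ne i$.

The function $e$ tends to zero at infinity and is subharmonic off $(\supp\mu)/\rho$. If it has a positive maximum, the maximum is attained at a point $y$ of that set. By \eqref{mean} with $R=2L$, no particle lies within distance $L$ of $y$. Since $W_\rho(y)=0$, Lemma \ref{addremove} 3) shows that $e\le\vartheta$ everywhere.

Apply \eqref{mean} to $e_i$ at $y_i$ with $R=L^2$. The mean of $e_i$ is at most $\vartheta+q_i\Phi(R)\le\vartheta+CL^{1-n}$. By Lemma \ref{addremove} 2), and because $W\le0$ on $S$,
\begin{equation}\label{sep}
\sum_{j\ne i}q_j\big(\Phi(d_{ij})-\Phi(L^2)\big)^++|W_\rho(y_i)|+|e_i(y_i)|\le C(\vartheta+L^{1-n}).
\end{equation}
In $B_{L/2}(y_i)$ the function $e_i$ is within $C\eta L$ of a harmonic function, and on the boundary of this ball it is at most $\vartheta+CL^{2-n}$. Harnack's inequality and \eqref{sep} give $|e_i|\le C(\vartheta+L^{2-n})$ in $B_{L/4}(y_i)$. Outside the particles $e$ is superharmonic, so $|e|$ obeys the same bound outside these balls.

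In particular, the integral of $|e|$ over any unit ball is at most $C(1+\vartheta)$. Since $\langle\xi_0,\varphi\rangle=\rho\int e(x/\rho)\Delta\varphi(x)\,dx$, we get 3) with an additional factor $1+\vartheta$. Thus $\vartheta\le CL^{-2n}+C_*\tau(1+\vartheta)$. For small $\tau$ this forces $\vartheta\le L^{-n}$, and all the assertions follow. For the separation, note that $d_{ij}\le2L$ would make the sum in \eqref{sep} at least $cL^{2-n}$.
\end{proof}

By Lemma \ref{pot} 1) and (H2),
\begin{equation}\label{near}
\dist(\rho y_i,\Gamma)\le C_*\rho^{1/2},\quad|(\partial_\nu^+w+\partial_\nu^-w)(\rho y_i)|\le C_*\rho\qquad\text{if }\rho y_i\in D_2.
\end{equation}
For all admissible $t$ we now have $\|\xi\|\le C_*\rho$ and $\|\psi\|_Y=O(\rho)$, so Lemma \ref{feedback} 1) applies. Hence $g_i$ is harmonic if $\rho y_i\in D_2$, and then $|D^2g_i|\le CL^{-n}$ in $B_3$.

\section{Normal displacements}\label{S6}
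We show that $J(Z,\cdot)$ has a unique minimizer, and that the constraints $|t_i|\le\tau$ are not active there.

\begin{lem}\label{hess}
Let $\Lambda$ be large, and let $A$ be the Hessian of $J(Z,\cdot)$ at an admissible point. Suppose that $\dot t_j=0$ for $j\notin\cI$ and that $\dot t_i=1=\max|\dot t_j|$. Then
$$(A\dot t)_i\ge cQ+\Lambda\rho,\qquad\text{where }Q=\sum_j\gamma_{ij}(1-\dot t_j).$$
\end{lem}

\begin{proof}
Dots denote derivatives in the direction $\dot t$. With $b_j=\dot t_j\nu_j$,
\begin{equation}\label{gdot}
\begin{split}
\dot g_j(z)={}&\big(b_j\cdot\nabla(H_\rho+\psi_\rho)+\dot\psi_\rho\big)(x_j+z)\\
&-\sum_{l\ne j}\big((b_j-b_l)\cdot\nabla\Phi*\hat\sigma_l+\Phi*\dot m_l\big)(x_j-x_l+z).
\end{split}
\end{equation}
The contraction property gives $\max\|\dot f_j\|=O(1)$. Hence
\begin{equation}\label{xidot}
\dot\xi=\rho^n\sum q_l\dot t_l\delta'_{\rho y_l}+O(\rho^2),\qquad\|\dot\psi\|_Y=O(\rho).
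\end{equation}
We have $|b_j-b_l|\le(1-\dot t_j)+(1-\dot t_l)+C_*\rho\,d_{jl}$. After applying $\Pi$, the term of \eqref{gdot} containing $b_j-b_l$ is at most $C|b_j-b_l|d_{jl}^{-n-1}$. Therefore
$$\|\dot f_j\|\le C_*\rho+CL^{-n}(1-\dot t_j)+C\sum_l\gamma_{jl}\big(1-\dot t_l+\|\dot f_l\|\big),$$
and \eqref{absorb} yields
\begin{equation}\label{mdot}
\sum_j\gamma_{ij}\|\dot m_j\|\le CL^{-n}Q+C_*\rho.
\end{equation}

By \eqref{grad}, $(A\dot t)_i=\langle\dot m_i,\partial_{\nu_i}g_i\rangle+\langle\hat\sigma_i,\partial_{\nu_i}\dot g_i\rangle$. We insert \eqref{gdot}. The terms containing some $\dot m_j$ are bounded by $C$ times the left side of \eqref{mdot}. The interaction terms containing $m_i$ or $m_l$ are bounded by
$$CL^{-n}\sum_{l\ne i}|b_i-b_l|\,d_{il}^{-n-2}\le CL^{-n}Q+C_*\rho.$$
The terms with $H_\rho$ and $\psi_\rho$, and the pairing of $m_i$ with $\partial_{\nu_i}\dot\psi_\rho$, are bounded by $C_*\rho$. Two terms remain.

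The first is $-q_i\sum_{l\ne i}q_lD^2\Phi(x_i-x_l)[\nu_i,b_i-b_l]$. Write $b_i-b_l=(1-\dot t_l)\nu_i+\dot t_l(\nu_i-\nu_l)$. Let $\hat z$ be the direction of $z=x_i-x_l$. Then $-D^2\Phi(z)=\omega^{-1}|z|^{-n}(\mathrm{Id}-n\,\hat z\otimes\hat z)$, and $|\hat z\cdot\nu_i|\le C/d_{il}+C_*\rho\,d_{il}$. Thus
\begin{align*}
-D^2\Phi(z)[\nu_i,\nu_i]&\ge(2\omega)^{-1}d_{il}^{-n}-C_*\rho^2d_{il}^{2-n},\\
|D^2\Phi(z)[\nu_i,\nu_i-\nu_l]|&\le C_*(\rho\,d_{il}^{-n}+\rho^2d_{il}^{2-n}).
\end{align*}
By \eqref{geom}, the first term is at least $(2\omega)^{-1}q_i\sum_{l\ne i}q_ld_{il}^{-n}(1-\dot t_l)-C_*\rho$.

The second term is $q_i\partial_{\nu_i}\dot\psi(\rho x_i)$. By \eqref{xidot}, Lemma \ref{feedback} 2) and \eqref{k}, it is at least
$$q_i\rho^n\sum_lq_l\kappa(\rho y_i,\rho y_l)\big(1-(1-\dot t_l)\big)-C_*\rho.$$
Here $\rho^n\kappa(\rho y_i,\rho y_l)\le(4\omega)^{-1}d_{il}^{-n}$, so the part containing $1-\dot t_l$ is absorbed by half of the first term. By Lemma \ref{pot} 3), \eqref{near} and \eqref{kappa}, the other part is at least $(2\Lambda-o(1))\rho$. Altogether
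$$(A\dot t)_i\ge(c-CL^{-n})Q+(2\Lambda-C_*-o(1))\rho,$$
which proves the lemma.
\end{proof}

The normal forces at $t=0$ are singular integrals. A pointwise estimate would lose a factor $|\log\rho|$, so we estimate them in $\ell^p$.

\begin{lem}\label{force}
Let $p=32n$ and $F_i=\partial_{t_i}J(Z,0)$. Then $\rho^{n-1}\sum_{i\in\cI}|F_i|^p\le C_*\rho^p$.
\end{lem}

\begin{proof}
{\em Step 1: point charges.} For $\rho y_j\in D_2$ put
$$P_j=\partial_{\nu_j}\Big(H_\rho-\sum_{l\ne j}q_l\Phi(\cdot-y_l)\Big)(y_j),\qquad T_j=\sum_{l\ne j}q_l\frac{((y_j-y_l)\cdot\nu_j)(y_j-y_l)}{d_{jl}^{n+2}}.$$
We claim that
\begin{equation}\label{lp}
\rho^{n-1}\sum_{\rho y_j\in D_2}(|P_j|+|T_j|)^p\le C_*\rho^p.
\end{equation}
Spread the mass $\rho^{n-1}q_l$ uniformly over the patch $S\cap B_\rho(\rho y_l)$. This gives a bounded density $\tilde a$ on $S$. Put $\phi=\zeta a-\tilde a$, with $a=0$ off $\Gamma$. In the magnified variable, the barycenter of a patch is within $C_*\rho$ of $y_l$. So at distance $r\ge2$ from $y_l$, spreading changes the potential by at most $C_*(r^{-n}+\rho r^{1-n})$. By Lemma \ref{pot} 2), the single layer potential $\mathcal S\phi$ satisfies $|\mathcal S\phi|\le C_*\rho$ in $\R^n$. In particular $|\int\phi\,\varphi|\le C_*\rho\|\varphi\|_{C^2}$.

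Let $\mathcal K\phi(x)=\int_S\partial_{\nu(x)}\Phi(x-y)\phi(y)\,dy$. On a smooth hypersurface, $\mathcal S$ and $\mathcal K$ are classical pseudodifferential operators of order $-1$, and $\mathcal S$ is elliptic (see \cite[Chapters 7 and 13]{Ta} for this and for the $L^p$ theory). Let $S_1\subset S$ be a fixed compact neighborhood of $S_0$. The elliptic estimate gives $\|\phi\|_{W^{-1,p}}\le C_*\rho$, and so
$$\|\mathcal K\phi\|_{L^p(S_1)}\le C_*\rho,\qquad\|\nabla\mathcal K\phi\|_{L^p(S_1)}\le C_*\|\phi\|_{L^p}\le C_*.$$
Morrey's inequality on the disjoint patches now gives $\rho^{n-1}\sum|\mathcal K\phi(\rho y_j)|^p\le C_*\rho^p$.

On the $l$-th magnified patch, in graph coordinates, the derivatives of order $s\le2$ of $y\mapsto\partial_{\nu_j}\Phi(y_j-y)$ are at most $C_*\rho\,d_{jl}^{2-n-s}$. So spreading changes the $l$-th term of $P_j$ by at most $C_*(\rho\,d_{jl}^{-n}+\rho^2d_{jl}^{1-n})$. The $j$-th patch contributes at most $C_*\rho$ to $\mathcal K\tilde a(\rho y_j)$. By the jump relations, $\partial_\nu H-\mathcal K(\zeta a)=\frac12(\partial_\nu^+w+\partial_\nu^-w)$ on $S\cap D_2$. With \eqref{near} we obtain $|P_j-\mathcal K\phi(\rho y_j)|\le C_*\rho$. This proves \eqref{lp} for $P_j$.

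Next consider the kernel $k_1(x,y)=((x-y)\cdot\nu(x))(x-y)|x-y|^{-n-2}$ on $S$. In local coordinates it is the sum of a weakly singular kernel and a kernel which is smooth in $x$, and odd and homogeneous of degree $1-n$ in $x-y$. By the Calder\'on--Zygmund theorem its truncations are uniformly bounded on $L^p(S_1)$. Its gradient is at most $C_*|x-y|^{-n}$, so
$$\Big|\rho^{-1}T_j-\int_{|x-y|>3\rho}k_1(x,y)\tilde a(y)\,dy\Big|\le C_*$$
for every $x$ in the $j$-th patch. Integrating over the patches proves \eqref{lp} for $T_j$.

{\em Step 2: the remaining terms.} Let $R_j$ be the reflection in $\nu_j^\perp$. Put $g_j^o=g_j-g_j\circ R_j$ and $m_j^o=m_j-m_j\circ R_j$, and let $o_j=\sup_{B_3}|g_j^o|$. By Lemma \ref{one} 2), $\|m_j^o\|\le Co_j$. We claim that
\begin{equation}\label{odd}
o_j\le C(|P_j|+|T_j|)+C_*\rho+C\sum_l\gamma_{jl}\|m_l^o\|\qquad\text{if }\rho y_j\in D_2.
\end{equation}
Put $y=y_j-y_l$, so that $|R_jy-y|\le C_*\rho\,d_{jl}^2$. The $l$-th point charge contributes $-q_l(\Phi(y+z)-\Phi(R_jy+z))$ to $g_j^o$, and the third derivatives of this function are at most $C_*\rho\,d_{jl}^{-n}$. Also $|D^2H_\rho|\le C_*\rho$. By Taylor's formula, $H_\rho$ and the point charges together contribute at most $C(|P_j|+|T_j|)+C_*\rho$.

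At $t=0$ we have $\xi_1=0$. So Lemma \ref{feedback} 2) and \eqref{k} give $|\partial_\nu\psi(\rho y_j)|\le C_*\rho$, and $\psi_\rho$ contributes at most $C_*\rho$.

The odd part $m_l^o/2$ of $m_l$ contributes at most $C\gamma_{jl}\|m_l^o\|$. Up to sign, the even part $m_l^e$ contributes
$$\int m_l^e(z')\big(\Phi(y+z-z')-\Phi(R_jy+z-R_jR_lz')\big)\,dz'.$$
This function of $z$ is odd under $R_j$, so it vanishes at $0$. Since $m_l^e$ annihilates affine functions, its gradient is at most
$$C\big(d_{jl}^{-n-2}|R_jy-y|+d_{jl}^{-n-1}|R_j-R_l|\big)\le C_*\rho\,d_{jl}^{-n}.$$
This proves \eqref{odd}.

Put $s_j=|P_j|+|T_j|+\rho$ if $\rho y_j\in D_2$, and $s_j=1$ otherwise. By \eqref{odd}, \eqref{fsmall} and \eqref{absorb}, $o_i\le C_*(s_i+\sum_j\gamma_{ij}s_j)$ for $i\in\cI$. The particles outside $D_2/\rho$ are at distance at least $c_*/\rho$ from $y_i$, so they contribute at most $C_*\rho$ to this sum.

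Finally, $F_i=\langle\hat\sigma_i,\partial_{\nu_i}g_i\rangle$. The normal derivative of the even part of $g_i$ is odd and bounded by $C$, and it pairs only with $m_i^o$. Hence $|F_i|\le Co_i$. The matrix $(\gamma_{ij})$ is bounded on $\ell^p$ by \eqref{geom}, so the lemma follows from \eqref{lp}.
\end{proof}

\begin{lem}\label{interior}
The function $J(Z,\cdot)$ has a unique admissible minimizer $t$, and $\max|t_i|\le C_*\Lambda^{-1/2}$.
\end{lem}

\begin{proof}
For $i\in\cI$ let $(\mathcal Lt)_i=\sum_j\gamma_{ij}(t_i-t_j)$, where the sum runs over all particles. Lemma \ref{hess} says that the symmetric matrix $B=A-c\mathcal L-\Lambda\rho\,\mathrm{Id}$ satisfies $B_{ii}\ge\sum_{j\ne i}|B_{ij}|$. Hence $\langle Bt,\Theta(t)\rangle\ge0$ for every odd nondecreasing function $\Theta$, applied componentwise. In particular $A$ is positive definite, so the minimizer $t$ is unique.

For $\lambda\ge0$ let $E=\{i:|t_i|>\lambda\}$ and $m=m(\lambda)=\rho^{n-1}\#E$. Let $\Theta(s)=\mathrm{sign}\,s$ for $|s|>\lambda$, and $\Theta(s)=0$ otherwise. The direction $-\Theta(t)$ points into the admissible set, so $\langle\nabla_tJ(Z,t),\Theta(t)\rangle\le0$. Integrating the Hessian from $0$ to $t$, we find
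\begin{equation}\label{stamp}
\sum_{i\in E}(|t_i|-\lambda)\Big(c\sum_{j\notin E}\gamma_{ij}+\Lambda\rho\Big)\le\sum_{i\in E}|F_i|.
\end{equation}

Let $i\in E$. Then $m\ge\rho^{n-1}$, so $r=m^{1/(4n)}\ge\rho^{1/4}$. Suppose that $m\le c_*$, with $c_*$ small. By \eqref{near}, (H2) and Lemma \ref{pot} 3),
$$\rho^{n-1}\sum_{j\notin E,\ d_{ij}\le3r/\rho}q_j\ \ge\ \mu(B_{2r}(\rho y_i))-C\rho\,r^{n-2}-Cm\ \ge\ c_*r^{n-1/2}.$$
Hence $\sum_{j\notin E}\gamma_{ij}\ge c_*\rho\,r^{-1/2}=c_*\rho\,m^{-4/p}$. By the inequality of arithmetic and geometric means, the bracket in \eqref{stamp} is at least $c_*\rho\Lambda^{1/2}m^{-2/p}$. For $m>c_*$ the same bound comes from the term $\Lambda\rho$ alone. H\"older's inequality and Lemma \ref{force} now give
$$N(\lambda):=\int_\lambda^\infty m(s)\,ds=\rho^{n-1}\sum_{i\in E}(|t_i|-\lambda)\le\varepsilon\,m(\lambda)^{1+1/p},\qquad\varepsilon=C_*\Lambda^{-1/2}.$$
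Thus $N(0)\le C_*\varepsilon$ and $-N'\ge(N/\varepsilon)^{p/(p+1)}$. It follows that $N(\lambda)=0$ for $\lambda\ge C_*\varepsilon$.
\end{proof}

\section{Convergence}\label{S7}
\begin{proof}[Proof of Proposition \ref{sheet}]
Choose $\Lambda$ so large that $\max|t_i|<\tau$ in Lemma \ref{interior}, and let $i\in\cI$. Then $\partial_{t_i}J=0$. Since the minimizer $t$ is unique, $\cF$ is differentiable at $Z$ with respect to $(y_i,q_i)$, and its derivatives are those of $J(\cdot,t)$. By \eqref{grad}, \eqref{fsmall} and Lemma \ref{pot} 1),
$$|\partial_{q_i}J-\partial_qG(q_i,0)|\le CL^{1-n}.$$
In view of Lemma \ref{one} 3), maximality excludes the endpoints of $I$. By Lemma \ref{pot} 1) and \eqref{near}, $y_i$ can be moved in every direction tangent to $S/\rho$. These motions and that of $t_i$ together move $x_i$ in all directions. Hence
\begin{equation}\label{crit}
\partial_{q_i}J=0,\qquad\nabla_{x_i}J=0\qquad\text{for }i\in\cI.
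\end{equation}

Let $K_i$, $\alpha_i$, $b_i$ be given by Lemma \ref{one} for $(q_i,f_i)$. Since $g_i$ is harmonic, $g_i=g_i(0)+\nabla g_i(0)\cdot z+f_i$. The first equation in \eqref{crit} says that $\alpha_i=c_0+g_i(0)$. The second says that $\int\nabla g_i\,d\sigma_{K_i}=0$, and so $b_i=\nabla g_i(0)$ by \eqref{single}. Thus
\begin{equation}\label{exact}
c_0+g_i=\Phi*\sigma_{K_i}\quad\text{on }K_i.
\end{equation}
For $i\in\cI$ replace $\sigma_i$ by $\sigma_{x_i+K_i}$, which does not change its potential outside $\overline{B_2(x_i)}$. Call the new discrepancy $\tilde\xi$, and put
$$v=w-\Phi*\tilde\xi+c_0\rho+\psi.$$
By \eqref{exact} and Lemma \ref{feedback} 1), $v$ is a perforated solution in a fixed neighborhood of $\overline{D'}$. Its holes are $K'$ and the sets $\rho(x_i+K_i)$.

Outside the balls $B_{L/4}(y_j)$ we have
$$v_\rho=W_\rho+c_0+\psi_\rho+\tilde e,\qquad\tilde e=-(\Phi*\xi)_\rho.$$
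By \eqref{shift} and Lemma \ref{pot} 2), $|\tilde e|\le c_0/8$ there. By \eqref{psi} there is a neighborhood $U'\subset U$ of $S_0$, independent of $\rho$, such that $|\psi_\rho|\le c_0/8$ in $U'/\rho$. For $i\in\cI$, Lemma \ref{pot} 1), \eqref{near} and (H1) give $|W_\rho|\le c_0/8$ in $B_{L/4}(y_i)$. So $c_0/2\le v_\rho\le2c_0$ on $\partial B_{L/4}(y_i)$. By the maximum principle, $0<v_\rho\le2c_0$ in this ball outside the hole. Together with Lemma \ref{feedback} 1), these bounds show that $v\to w$ uniformly.

In case (i) they show that $v>0$ in $U'\cap D'$ outside the holes. On $\overline{D'}\setminus(U'\cup V)$ the function $w$ has a positive lower bound, so $v>0$ there too. The maximum principle then gives $v>0$ in $V\setminus K'$.

In case (ii) put $\eta'=\eta/(2n)$. Let $x\in D'$ be a zero of $v$ outside the holes, and let $B$ be the ball of radius $c_0/(2\eta')$ around $x/\rho$. If $x\in U'$, then $W_\rho(x/\rho)\le-3c_0/4$, so $W_\rho\le-c_0/4$ in $B$. Hence $B$ meets neither $\Gamma/\rho$ nor any $B_{L/4}(y_j)$. If $x\notin U'$, the same is true for small $\rho$. So $\tilde e$ is harmonic in $B$, and $|\nabla\tilde e(x/\rho)|\le n\eta'/4$. Therefore $|\nabla v(x)|\le\eta'+n\eta'/4+O(\rho)\le\eta/2$.
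\end{proof}

\section{Existence of degenerate singularities}\label{S8}
We begin by removing the sign changes of a perforated solution.

\begin{lem}\label{modulus}
Let $\Omega$ be bounded, open and convex. Suppose that on every convex $\Omega'\Subset\Omega$ the function $u$ is a uniform limit of functions $|v_k|$, where the $v_k$ are perforated solutions whose largest hole diameters tend to zero. Suppose also that $|\nabla v_k|\le\eta/2$ at all zeros outside the holes. Then $u$ is attainable in $\Omega$.
\end{lem}

\begin{proof}
Fix a convex $\Omega'\Subset\Omega$. Take an approximating sequence on a larger convex set, and let $v=v_k$ with $k$ large. After trimming, $v$ is defined in an open set $D\supset\overline{\Omega'}$ which has connected complement and contains the holes $K$. Choose an open set $D'\Subset D$ containing $\overline{\Omega'}\cup K$. Choose $V\Subset D'$ as in Lemma \ref{persist}, so small that $v>0$ in $\overline V\setminus K$.

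For harmonic polynomials $h_1,\dots,h_N$ and small $\lambda\in\R^N$, Lemma \ref{persist} with $\ell=0$ and $g=\sum\lambda_lh_l$ gives perforated solutions
$$v^\lambda=v+g+p-\Phi*(\sigma_{K'}-\sigma_K)\quad\text{in }D.$$
Let $x$ be a zero of $v$ in $\overline{D'}\setminus V$. By Runge's theorem there is a harmonic polynomial which is close to $1$ at $x$ and arbitrarily small on $V$. If it is one of the $h_l$, then $\nabla_\lambda v^\lambda(x)\ne0$ at $\lambda=0$. By compactness, finitely many $h_l$ serve for all such $x$.

For small $\lambda$ we have $v^\lambda>0$ in $\overline V\setminus K'$, and the zeros of $v^\lambda$ in $\overline{D'}\setminus V$ are close to those of $v$. By the parametric Sard theorem there are arbitrarily small $\lambda$ such that $0<|\nabla v^\lambda|\le\eta$ on
$$S=\{v^\lambda=0\}\cap D'\setminus K'.$$
No compact subset of $S$ disconnects $\R^n$. Indeed, a bounded component of its complement would lie in $D$, because $\R^n\setminus D$ is connected. By the maximum principle $v^\lambda$ would vanish in that component, which contradicts $\nabla v^\lambda\ne0$ on $S$.

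So $w=|v^\lambda|$ satisfies (H1) and (H2) in $D'$, with $\Gamma=S$ and $a=2|\nabla v^\lambda|$. By Proposition \ref{sheet} (i), it is a uniform limit of classical solutions in $\Omega'$. Choosing first $k$, then $\lambda$, then $\rho$, we obtain classical solutions which converge to $u$ and whose hole diameters tend to zero. This is (a). For (b), do the same on a larger convex set, trim, apply Proposition \ref{eps}, and take a diagonal family.
\end{proof}

\begin{proof}[Proof of Theorem B]
1) Take $\eta_0=\eta/2$ and $v_k=h$ in Lemma \ref{modulus}.

2) Since $h$ is harmonic, $A_0(0,\cdot,y)$ is a linear combination of $\cos(k\theta/2)$ and $\sin(k\theta/2)$. We choose the origin of $\theta$ so that $A_0(0,\theta,x^0)$ is a positive multiple of $\sin(k\theta/2)$. Let $\mathbf e$ be the constant unit vector which at $x^0$ is normal to $\Sigma$ and has direction $\theta=0$. Put $j=(k-3)/2$. Then $\partial_{\mathbf e}^jh$ is harmonic for $r>0$, and
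$$\partial_{\mathbf e}^jh=r^{3/2}A_1(r,\theta,y),$$
where $A_1$ is smooth up to $r=0$ and $A_1(0,\theta,x^0)$ is a positive multiple of $\sin(3\theta/2)$. For $0<s\le1$ put
$$h_s=h+s\,\partial_{\mathbf e}^jh=r^{3/2}(r^jA_0+sA_1).$$

Let $\theta_0=\pi/(2k)$. For $(r,y)$ near $(0,x^0)$, both $A_0$ and $A_1$ have positive $\theta$-derivative on $[-\theta_0,\theta_0]$, are negative at $-\theta_0$ and are positive at $\theta_0$. Choose a ball $\Omega$ around $x^0$, independent of $s$, in which this holds and in which $|\nabla h_s|\le\eta/(2n)$. In the sector $|\theta|\le\theta_0$ the zero set of $h_s$ is a graph $\theta=\theta_s(r,y)$, and $\theta_s$ is smooth up to $r=0$. Extend $\theta_s$ smoothly to $r>-r_s$, with $r_s>0$ small, and let
$$\Gamma=\{z=re^{i\theta_s(r,y)}:r\ge0\}\cap\Omega,\qquad S=\{z=re^{i\theta_s(r,y)}:r>-r_s\}\cap\Omega.$$
Then $S$ is a smooth hypersurface. It is contained in an embedded disc, so its compact subsets do not disconnect $\R^n$.

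Let $w$ be the branch of $h_s$ on $\theta_s<\theta<\theta_s+2\pi$, extended by zero to $\Gamma$. It is Lipschitz, harmonic off $\Gamma$, and $C^1$ up to $S$ from either side. In the sector around $\Gamma$ it equals $|h_s|$. Thus (H1) holds with $K=\emptyset$ and
$$a=2|\nabla h_s|\ge c_s\,r^{1/2},\qquad c_s>0.$$
This gives the density bound in (H2), and $\partial_\nu^+w+\partial_\nu^-w=0$ on $\Gamma$.

It remains to check (H2) on $S\setminus\Gamma$. Near $\Sigma$,
$$w=r^{3/2}\Big(b(y)\sin\tfrac32\big(\theta-\theta_s(0,y)\big)+rA_2(r,\theta,y)\Big),$$
with $b>0$ and $A_2$ smooth. On $S\setminus\Gamma$ we have $\theta=\theta_s(0,y)+\pi+O(r)$, and the normal differs from the angular direction by $O(r)$. Hence
$$w=-b\,r^{3/2}(1+O(r)),\qquad\partial_\nu w=O(r^{3/2})\qquad\text{on }S\setminus\Gamma.$$
So (H2) holds if $r_s$ is small.

By Proposition \ref{sheet} (ii), $w$ is a locally uniform limit of perforated solutions as required in Lemma \ref{modulus}. Since $|w|=|h_s|\to u$ as $s\to0$, that lemma shows that $u$ is attainable in $\Omega$.
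\end{proof}

\begin{proof}[Proof of Theorem A]
By \eqref{dv}, $u$ belongs locally to the class studied by Tavares and Terracini. They prove the following (\cite[Theorem 1.1 and Sections 2, 5, 6]{TT}). The frequency is monotone in the radius. At a zero of $u$ the order is either $1$ or at least $1+\alpha$, for some $\alpha=\alpha(n)\in(0,1)$. Near a point of order $1$ the zero set is a $C^1$ hypersurface, on whose two sides $|\nabla u|$ has the same nonzero limit.

Thus $\mathcal D$ is the closed set of zeros of order greater than $1$, and locally $u\le C\dist(\cdot,\mathcal D)^{1+\alpha}$. In a ball disjoint from $\mathcal D$, changing the sign of $u$ across the zero set produces a harmonic function. By interior estimates, $\{\pm u\}$ is a two-valued $C^{1,\alpha}$ harmonic function with branch set $\mathcal B$.

For such functions Krummel \cite[Theorems 1.1 and 1.2]{Kr} proves that $\mathcal B\setminus\mathcal J$ is open and dense in $\mathcal B$. He shows that it is an analytic submanifold of codimension two, on which the order takes values $k/2$ with $k\ge3$ odd, and that the order on $\mathcal J$ exceeds $3/2$. This gives the assertions about $\mathcal D\setminus\mathcal J$.

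If $x^0\in\mathcal D\setminus\mathcal B$, then $u=|h|$ near $x^0$ with $h$ harmonic and $\nabla h(x^0)=0$. Theorem B 1) applies in a small ball.

Let $x^0\in\mathcal B\setminus\mathcal J$, and take $\Sigma=\mathcal B$ near $x^0$. Then $u=|h|$, where $h$ is harmonic off $\Sigma$ and changes sign around $\Sigma$. We recall why $r^{-1/2}h$ is smooth in $(r,\theta,y)$ up to $r=0$ (see \cite{Ma}, \cite{Do}). Let $\tilde h$ be $h$ times the square root of the volume density in normal coordinates. It solves $\Delta_z\tilde h=\mathcal M\tilde h$, where $\mathcal M$ involves only $\partial_y$ and $\partial_\theta$ and has coefficients smooth in $(y,z)$. By \cite[Proposition 5]{Do}, all derivatives of $\tilde h$ with respect to $r\partial_r$, $\partial_\theta$ and $\partial_y$ are locally bounded. The operator $\mathcal M$ preserves formal series
$$\mathrm{Re}\sum_{a,b\ge0}c_{ab}(y)\,z^{a+1/2}\bar z^{\,b},$$
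and $z^{a+1/2}\bar z^{\,b}$ is a nonzero multiple of $\Delta_z(z^{a+3/2}\bar z^{\,b+1})$. Solving the planar equation order by order therefore gives an asymptotic expansion of this form, which may be differentiated.

The order of $u$ equals $k/2$ at all points of $\Sigma$ near $x^0$. So the terms of lower order in $r$ vanish identically, and the term of order $k/2$ does not vanish at $x^0$. This is \eqref{junction}, and Theorem B 2) applies.
\end{proof}

\begin{remark}
The approximations of a junction have two scales. One of the sheets is replaced by holes first. The remaining sheets then merge into the nodal set of a single-valued function, which stays away from these holes, and that nodal set is replaced by much smaller holes. This uses a branch cut that lies on a smooth hypersurface. At a point of $\mathcal J$ such a cut need not exist, and we do not know whether $u$ is always attainable there.
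\end{remark}

\end{document}
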